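\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Optimal exponents in the discretized Elekes--Szab\'o problem\\ for regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P(x,y)$ be a smooth function with non-vanishing Blaschke curvature. We count solutions, at resolution $\delta$, when each variable is confined to a set that is at most $\alpha$-dimensional at every location and scale, for instance an Ahlfors regular set.

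For $\alpha\le 1/2$, the equation $P(x,y)=P(x',y')$ has at most $\delta^{-5\alpha/2-o(1)}$ solutions, and this exponent is optimal for every $P$. The same bound holds for general non-degenerate equations in four variables. The equation $z=P(x,y)$ has at most $\delta^{-5\alpha/3-O(\alpha^2)}$ solutions, and the exponent $5\alpha/3$ is approached for every $P$. Thus the Elekes--Szab\'o exponent of regular sets tends to $5/3$ as $\alpha\to0$. This lies strictly between the exponents $3/2$ and $12/7$ that arise for finite sets. We give an application to distances from three points.
\end{abstract}

\section{Introduction}
How many points of a Cartesian product can lie on a curved surface? For finite sets this is the Elekes--Szab\'o problem. Raz and Zahl \cite{RZ} studied its analogue for fractal sets at a single scale $\delta$, and showed that Blaschke curvature forces a power saving over the trivial bound. Their saving is not explicit. In this paper we ask what the correct exponents are, and we find them for the following class of functions and sets. We write $\cE_\delta$ for the $\delta$-covering number.

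\begin{defn}
A smooth function $P(x,y)$ is \emph{curved} at a point if none of
\[
\partial_xP,\qquad \partial_yP,\qquad \partial_x\partial_y\log|\partial_xP/\partial_yP|
\]
vanishes there. The last condition says that the 3-web $(x,y,P)$ has non-zero Blaschke curvature. It is unaffected if we permute the three functions \cite{Bl}.
\end{defn}

\begin{defn}
A set $A\subset\RR$ is \emph{upper $(\alpha,K)$-regular} if $\cE_r(A\cap I)\le K(|I|/r)^\alpha$ for every interval $I$ and every $0<r\le |I|$.
\end{defn}

Every subset of an Ahlfors $\alpha$-regular set has this property for some $K$. So does every bounded set of Assouad dimension less than $\alpha$. No arithmetic or dynamical structure is assumed.

\subsection{Three variables}
Elekes and Szab\'o \cite{ES} proved that an algebraic surface which does not come from a group contains $O(n^{2-c})$ points of an $n\times n\times n$ grid. Raz, Sharir, and de Zeeuw \cite{RSZ} obtained the exponent $11/6$, and over the reals Solymosi and Zahl \cite{SZ} improved this to $12/7$. Makhul, Roche-Newton, Warren, and de Zeeuw \cite{MRWZ} gave examples with about $n^{3/2}$ points.

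In the discretized problem $n$ is replaced by $\delta^{-\alpha}$, and we count
\[
N_\delta(A,B,C)=\cE_\delta\big(\{(x,y,z)\in A\times B\times C\colon |P(x,y)-z|\le\delta\}\big).
\]
The trivial bound is $O(\delta^{-2\alpha})$, and the theorem of Raz and Zahl on 3-webs corresponds to a saving of $\delta^{c(\alpha)}$. Define
\begin{equation}\label{sigma}
\sigma(\alpha)=\frac{5\alpha}{3}+\frac{2\alpha^2}{3(1+\alpha)} .
\end{equation}

\begin{thm}\label{three}
Let $P$ be curved on $[0,1]^2$, let $0<\alpha<1$, and let $\eps>0$.
\begin{enumerate}
\item[(a)] For each $K$, the following holds for all sufficiently small $\delta$. If $A,B\subset[0,1]$ and $C\subset\RR$ are upper $(\alpha,K)$-regular, then
\[
N_\delta(A,B,C)\le\delta^{-\sigma(\alpha)-\eps}.
\]
\item[(b)] There exists $K$ so that for all sufficiently small $\delta$, there are upper $(\alpha,K)$-regular sets with $N_\delta(A,B,C)\ge\delta^{-5\alpha/3+\eps}$.
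\end{enumerate}
\end{thm}

Hence the optimal exponent, divided by $\alpha$, tends to $5/3$ as $\alpha\to0$, whichever curved function we choose. In particular, the analogue of the bound $n^{3/2+o(1)}$ is false for every $P$.

\subsection{Energy dispersion and four variables}
The main technical result of \cite{RZ} is an energy dispersion estimate. It bounds
\[
E_\delta(A,B)=\cE_\delta\big(\{(x,x',y,y')\in A^2\times B^2\colon |P(x,y)-P(x',y')|\le\delta\}\big)
\]
by $\delta^{-3\alpha+c}$. Explicit expansion estimates for general Borel sets were later obtained by Pham \cite{Ph} in large dimension, by Demeter and O'Regan \cite{DO} for $P=x(x+y)$, and by Li, Pham, Pham, and Shen \cite{LPPS} for analytic $P$. For small $\alpha$ the last two papers reach the dimension bound $4\alpha/3$, which corresponds to the energy exponent $8\alpha/3$. For regular sets we obtain the optimal exponent. Define
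\[
e(\alpha)=2\alpha+\max(\alpha/2,\ \alpha^2),\qquad\text{so that } e(\alpha)=5\alpha/2\ \text{ when }\ \alpha\le1/2.
\]

\begin{thm}\label{energy}
Let $P$ be curved on $[0,1]^2$, let $0<\alpha<1$, and let $\eps>0$.
\begin{enumerate}
\item[(a)] For each $K$, the following holds for all sufficiently small $\delta$. If $A,B\subset[0,1]$ are upper $(\alpha,K)$-regular, then $E_\delta(A,B)\le\delta^{-e(\alpha)-\eps}$.
\item[(b)] There exists $K$ so that for all sufficiently small $\delta$, there are upper $(\alpha,K)$-regular sets with $E_\delta(A,B)\ge\delta^{-5\alpha/2+\eps}$.
\end{enumerate}
\end{thm}

By Cauchy--Schwarz, part (a) also gives $N_\delta(A,B,C)\le\delta^{-7\alpha/4-\eps}$ for all $\alpha\le1/2$.

For algebraic hypersurfaces in four variables and finite sets, Raz, Sharir, and de Zeeuw \cite{RSZ4} proved the bound $O(n^{8/3})$. Our next result is a version for regular sets.

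\begin{thm}\label{four}
Let $F(x,x',y,y')$ be smooth near $[0,1]^4$. Suppose that at each zero of $F$, the four first partial derivatives are non-zero, and so is
\begin{equation}\label{MA}
\det\begin{pmatrix}0&F_y&F_{y'}\\ F_x&F_{xy}&F_{xy'}\\ F_{x'}&F_{x'y}&F_{x'y'}\end{pmatrix}.
\end{equation}
Let $0<\alpha<1$ and $K,\eps>0$. Then for all sufficiently small $\delta$ and all upper $(\alpha,K)$-regular sets $A_1,\dots,A_4\subset[0,1]$,
\[
\cE_\delta\big(\{|F|\le\delta\}\cap(A_1\times A_2\times A_3\times A_4)\big)\le\delta^{-e(\alpha)-\eps}.
\]
When $\alpha\le1/2$, the exponent $e(\alpha)$ cannot be lowered in general.
\end{thm}

\begin{rem}
These theorems leave three things open. Theorem \ref{three} has a gap of order $\alpha^2$, which we have not been able to remove. We do not claim that $e(\alpha)$ is optimal when $\alpha>1/2$. Finally, the proofs need $K$ to stay bounded as $\delta\to0$, so they do not cover general $(\delta,\alpha)$-sets in the sense of Katz and Tao \cite{KT}. For linear projections, allowing $K=\delta^{-\eps}$ is known to change the answer \cite{OR}.
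\end{rem}

\subsection{Distances from three points}
Let $\Delta_p(X)=\{|p-q|\colon q\in X\}$. Raz and Zahl showed that three non-collinear points cannot all have small distance sets at a single scale. Theorem \ref{three} gives the following estimate, valid for arbitrary sets. Here $\dim_P$ is packing dimension and $\dim_A$ is Assouad dimension.

\begin{cor}\label{pins}
Let $p_1,p_2,p_3\in\RR^2$ be non-collinear, let $X\subset\RR^2$, and let $0<\alpha<1$. If $\dim_A\Delta_{p_i}(X)\le\alpha$ for $i=1,2,3$, then $\dim_PX\le\sigma(\alpha)$.
\end{cor}

Our examples also show that the gain $c(\alpha)$ in the theorems of \cite{RZ} on three points and on 3-webs is at most $\alpha/6$. See Remark \ref{twothirds}.

\subsection{Proof ideas}
As in \cite{RSZ,RZ}, we regard a solution of $P(x,y)=P(x',y')$ as an incidence between the point $(x,x')$ and a curve indexed by $(y,y')$. Suppose the curves through a typical point fan out at angle $2^{-i}$, and the points on a typical curve spread out at distance $2^{-j}$. We then run a random walk on incidences, alternately turning the curve about the point and sliding the point along the curve. These two motions do not commute, and the walk diffuses in the third direction with steps of size $2^{-i-j}$. For most pairs $(i,j)$ the steps are almost independent. It follows that the incidences look uniformly distributed in the third direction at scale $2^{-i-j}$. We call this \emph{saturation}.

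A regular set of dimension $\alpha$ supplies only $\alpha$ bits per dyadic scale. Each saturated scale therefore uses up $1-\alpha$ bits that would otherwise have counted towards the number of incidences. Comparing this cost with the gain gives Proposition \ref{main}, from which all of our upper bounds follow. For Theorem \ref{three} we apply it only to pairs of solutions at distance at most $\delta^{1/3}$. The idea of using nearby pairs is due to Solymosi and Zahl \cite{SZ}. The scale $\delta^{1/3}$ appears because every 3-web is flat up to cubic errors.

The use of the Berry--Esseen theorem to produce saturation comes from Hochman \cite{Ho}. The principle that regular sets obey much stronger projection and incidence estimates than general sets is due to Orponen \cite{Or} and Wu \cite{Wu}. It was developed for Furstenberg sets by Orponen and Shmerkin \cite{OS} and by Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ}. Our saturation lemma is in the spirit of those works. We prove it directly, since we need it for arbitrary distributions of incidences, with no assumption on the scales at which they spread out.

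\subsection{Structure of the paper}
Section \ref{satSec} proves the saturation lemma, and Section \ref{incSec} deduces the incidence inequality. Section \ref{energySec} contains the upper bounds in Theorems \ref{energy} and \ref{four}. Section \ref{threeSec} proves Theorem \ref{three}(a) and Corollary \ref{pins}. The examples are in Section \ref{exSec}.

\subsection{Notation}
Logarithms are to base 2, and $t_+=\max(t,0)$. We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, where $C$ may depend on $\alpha$, $K$, and the fixed functions $P$ and $F$. Such constants never depend on the scales, or on the parameters $m,M,n$ introduced below, unless a subscript says so. A rectangle is a product of compact intervals.

\section{Information and saturation}\label{satSec}
In this section we prove that spreading in both angle and position forces saturation. We start with some standard facts about information.

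\subsection{Information functions}
Let $X$ and $Y$ be random variables taking finitely many values. We write $\iota(X|Y)$ for the non-negative random variable that equals $-\log\PP(X=x\mid Y=y)$ on the event $\{X=x,\ Y=y\}$. For real random variables, $\xi\preceq\eta$ means that $\EE(\xi-\eta)_+=O(1)$. We say that $Y$ \emph{controls} $Y'$ if $Y'$ takes $O(1)$ values for each value of $Y$.

\begin{lem}\label{info}
The following hold.
\begin{enumerate}
\item[(a)] $\iota(X,X'|Y)=\iota(X|Y)+\iota(X'|X,Y)$.
\item[(b)] If $X$ takes at most $N$ values for each value of $Y$, then $\iota(X|Y)\preceq\log N$.
\item[(c)] If $Y$ controls $Y'$, then $\iota(X|Y)\preceq\iota(X|Y')$.
\item[(d)] If $(X,Y)$ controls $X'$, then $\iota(X'|Y)\preceq\iota(X|Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is immediate. Summing over values gives $\EE\,2^{\iota(X|Y)}\le N$ in the setting of (b), and gives $\EE\,2^{\iota(X|Y,Y')-\iota(X|Y')}\le1$ in general. Since $t_+\le2^t$, we obtain (b), and also $\iota(X|Y,Y')\preceq\iota(X|Y')$. Now (c) follows from $\iota(X|Y)\le\iota(Y'|Y)+\iota(X|Y,Y')$, and (d) follows from $\iota(X'|Y)\le\iota(X|Y)+\iota(X'|X,Y)$.
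\end{proof}

\subsection{The saturation lemma}
A \emph{flag} is a pair $\omega=(x,\gamma)$, where $\gamma$ is a $C^2$ function on $[x-1/K,\,x+1/K]$ with $|\gamma''|\le K$. Its slope is $\theta=\gamma'(x)$. Let $\omega$ be a random flag taking finitely many values.

We use three dyadic grids, one each for positions, slopes, and heights. They are translated by independent uniform elements of $[0,1]$, which are independent of $\omega$. We write $[X]_k$ for the cell of length $2^{-k}$ containing $X$ in the appropriate grid, and $X^{(k)}$ for its left endpoint. Conditional laws and information functions are computed with the translations fixed. The symbols $\PP$ and $\EE$ also average over the translations.

Let $\zeta_i=\gamma(x)-\theta^{(i)}x$, which we treat as a height, and define
\begin{align*}
\cP_{i,j}&=\big([\theta]_i,\ [x]_j,\ [\zeta_i]_{i+j}\big),\\
\cC_{i,j}&=\big([x]_j,\ [\gamma'(x^{(j)})]_i,\ [\gamma(x^{(j)})]_{i+j}\big).
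\end{align*}
The first records the point to a given accuracy, and the second records the curve. For fixed $i$, the variables $\cP_{i,j}$ are nested in $j$. For fixed $j$, the variables $\cC_{i,j}$ are nested in $i$.

\begin{lem}\label{sat}
For each integer $m\ge1$ there is a multiple $M=M(m,K)$ of $m$ with the following property. For $M\le i\le j-M$, let $\mathrm{Bad}(i,j)$ be the event that
\begin{gather}
\iota\big([\theta]_{i+m}\,\big|\,\cP_{i,j-M}\big)\ge\sqrt m,\qquad \iota\big([x]_{j+m}\,\big|\,\cC_{i-M,j}\big)\ge\sqrt m,\label{active}\\
\iota\big([\zeta_i]_{i+j}\,\big|\,\cP_{i,j-m},[x]_j\big)\le m-\sqrt m.\label{unsat}
\end{gather}
Then $\PP(\mathrm{Bad}(i,j))\lesssim2^{-\sqrt m/2}+e_{i,j}$, where $e_{i,j}\ge0$ and $\sum_{i,j\le T}e_{i,j}=O_m(T^{3/2})$ for every $T$.
\end{lem}

\begin{proof}
Choose $n=n(m)$ so large that if $p_1,p_3,\dots,p_{2n-1}$ are i.i.d.\ in $[0,1]$ with variance at least $2^{-3m}$, then
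\begin{equation}\label{nchoice}
\sum_{r<n}(p_{2r-1}-p_{2r+1})^2\ge2^{5m}\quad\text{with probability at least }1-2^{-m}.
\end{equation}
This is possible by Chebyshev's inequality, applied to the terms with $r$ odd. Then choose $M$ with $2^M\ge K$ and $n2^{-M}\le2^{-m}$.

Fix $(i,j)$ and define
\[
p=2^i(\theta^{(i+M)}-\theta^{(i)}),\quad q=2^j(x^{(j+M)}-x^{(j)}),\quad Z=2^{i+j}\zeta_i,\quad Z^*=2^{i+j}\big(\gamma(x^{(j)})-\theta^{(i)}x^{(j)}\big).
\]
Both $p$ and $q$ lie in $[0,1)$. Since $j\ge i+M$, Taylor's theorem gives
\begin{equation}\label{heis}
Z=Z^*+pq+O(2^{-M}),\qquad \gamma'(x^{(j)})=\theta+O(2^{-i-M}).
\end{equation}

\medskip\noindent\textbf{Reduction to large variance.}
Let $\pi$ be the law of $p$ given $\cP_{i,j-M}$, and let $\varpi$ be the law of $q$ given $\cC_{i-M,j}$. Let $S$ be the event that both have variance at least $2^{-3m}$.

If $\pi$ has smaller variance, then all but $2^{-m}$ of its mass corresponds to three values of $[\theta]_{i+m}$. The first inequality in \eqref{active} then has conditional probability at most $2^{-m}+3\cdot2^{-\sqrt m}$. The same applies to $\varpi$. It therefore suffices to bound the probability that $S$ and \eqref{unsat} both occur.

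\medskip\noindent\textbf{The random walk.}
Let $\omega_0=\omega$. Obtain $\omega_{2r-1}$ by resampling $\omega_{2r-2}$ conditionally on $\cP_{i,j+M}$. Obtain $\omega_{2r}$ by resampling $\omega_{2r-1}$ conditionally on $\cC_{i+M,j}$. For every choice of grids, each $\omega_r$ has the same law as $\omega$. We write $p_r,q_r,Z_r$ for the quantities attached to $\omega_r$.

An odd step preserves $\cP_{i,j-M}$, $[x]_j$, and $q$, and changes $Z$ by at most $2^{-M}$. By \eqref{heis}, it changes $\gamma'(x^{(j)})$ by $O(2^{-i})$ and $\gamma(x^{(j)})$ by $O(2^{-i-j})$. So it preserves $\cC_{i-M,j}$, unless one of these two numbers lies that close to the boundary of its cell. This has probability $O(2^{-M})$, because of the random translations.

An even step preserves $\cC_{i-M,j}$ and changes $\theta$ by $O(2^{-i-M})$. Outside an event of probability $O(2^{-M})$, it therefore preserves $[\theta]_i$, and changes $p$ and $Z^*$ by $O(2^{-M})$. By \eqref{heis} it then changes $Z$ by $O(1)$. Outside a further event of probability $O(2^{-M})$, it preserves $\cP_{i,j-M}$.

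Thus with probability $1-O(2^{-m})$, the variables $\cP_{i,j-M}$ and $\cC_{i-M,j}$ are constant along $\omega_0,\dots,\omega_{2n}$, and
\[
Z_{2n}=Z_0+\sum_{r=1}^np_{2r-1}(q_{2r}-q_{2r-2})+O(1).
\]
Summing by parts, we get
\begin{equation}\label{walk}
Z_{2n}=Z_0-p_1q_0+\Sigma+O(1),\qquad \Sigma=\sum_{r=1}^nc_rq_{2r},
\end{equation}
where $c_r=p_{2r-1}-p_{2r+1}$ for $r<n$, and $c_n=p_{2n-1}$.

\medskip\noindent\textbf{The steps are almost independent.}
Consider the conditional mutual informations, averaged over the translations,
\[
I_{i,j}=I\big([\theta]_{i+M};\cP_{i,j+M}\,\big|\,\cP_{i,j-M}\big),\qquad I'_{i,j}=I\big([x]_{j+M};\cC_{i+M,j}\,\big|\,\cC_{i-M,j}\big).
\]
For fixed $i$, the sum of $I_{i,j}$ over a residue class of $j$ modulo $2M$ telescopes. It is at most the conditional entropy $H([\theta]_{i+M}\,|\,[\theta]_i)\le M$. Hence $\sum_jI_{i,j}\le2M^2$, and likewise $\sum_iI'_{i,j}\le2M^2$. By Cauchy--Schwarz, the numbers $e_{i,j}=n\big(\sqrt{I_{i,j}}+\sqrt{I'_{i,j}}\big)$ satisfy the required bound.

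Given the past, $p_{2r-1}$ has the law of $p$ conditioned on $\cP_{i,j+M}(\omega_{2r-2})$. By Pinsker's inequality, the expected total variation distance from this law to $\pi(\omega_{2r-2})$ is at most $\sqrt{I_{i,j}}$. Also $\pi(\omega_{2r-2})=\pi(\omega_0)$, unless one of the exceptional events above has already occurred. The same reasoning applies to $q_{2r}$ and $\varpi$.

Summing over the steps, we may replace $p_1,q_2,p_3,\dots,q_{2n}$ by variables that are independent given $\omega_0$, with laws $\pi(\omega_0)$ and $\varpi(\omega_0)$ alternately. The cost in total variation is $O(e_{i,j}+2^{-m})$.

\medskip\noindent\textbf{Anti-concentration.}
For fixed $[\theta]_i$ and $[x]_j$, the event \eqref{unsat} says that $Z$ lies in a certain union $L$ of unit intervals. At most $2^{m-\sqrt m}$ of these lie in each grid interval of length $2^m$. We compute the probability of $S$ and \eqref{unsat} using the flag $\omega_{2n}$. By the previous two steps, it is enough to bound the probability that $\omega_0\in S$ and $Z_0-p_1q_0+\Sigma$ lies within $O(1)$ of $L(\omega_0)$, for the independent variables.

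Condition on $\omega_0\in S$ and on the variables $p_{2r-1}$. By \eqref{nchoice}, we may suppose that $\Sigma$ has standard deviation $s\ge2^m$. It is a sum of independent terms bounded by 1. By the Berry--Esseen theorem, each interval of length $O(1)$ has probability $O(1/s)$.

By Chebyshev's inequality, $\Sigma$ is within $2^{\sqrt m/4}s$ of its mean, except with probability $2^{-\sqrt m/2}$. An interval of this length meets $O(2^{-3\sqrt m/4}s)$ of the unit intervals of $L(\omega_0)$. The total probability is therefore $O(2^{-\sqrt m/2})$.
\end{proof}

\section{An incidence inequality for regular sets}\label{incSec}
In this section we combine Lemma \ref{sat} with upper regularity. We think of $(x,u)$ as a point, and of $(y,v)$ as the curve $u=\Phi(\cdot,y,v)$.

\begin{defn}
Let $0\le D\le T$ be integers. A non-empty finite set $\cQ\subset[-K,K]^4$ of quadruples $(x,u,y,v)$ is a \emph{$(D,T)$-configuration}, with constants $\alpha$ and $K$, if the following two conditions hold, and still hold when $(x,u)$ and $(y,v)$ are exchanged.
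\begin{enumerate}
\item[(C1)] The values of $y$ form a $2^{-T}$-separated upper $(\alpha,K)$-regular set. For each $y$, the values of $v$ form a $2^{-D}$-separated upper $(\alpha,K)$-regular set.
\item[(C2)] The triples $(x,y,v)$ lie in a rectangle $R$. There is a function $\Phi$, with $C^2$ norm at most $K$ on the $1/K$-neighborhood of $R$, such that $|u-\Phi(x,y,v)|\le K2^{-D}$ on $\cQ$. The maps
\[
(x,y,v)\mapsto(x,y,\Phi)\qquad\text{and}\qquad(x,y,v)\mapsto(x,\Phi,\partial_x\Phi)
\]
are $K$-bi-Lipschitz on $R$.
\end{enumerate}
\end{defn}

Choose an element of $\cQ$ uniformly at random. Write $x_k=\lfloor2^kx\rfloor$ and $y_k=\lfloor2^ky\rfloor$. For real $0<k\le T$, define
\[
a(k)=\iota(x_k\,|\,y,v),\qquad b(k)=\iota(y_k\,|\,x,u),
\]
where $k$ is rounded up to an integer. Set $a(k)=b(k)=0$ for $k\le0$. These are non-decreasing random functions. Informally, $2^{a(k)}$ is the number of points on our curve, and $2^{b(k)}$ is the number of curves through our point, both counted at resolution $2^{-k}$.

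\begin{prop}\label{main}
Let $0<\alpha<1$ and $K,\eps>0$, and let $T$ be sufficiently large. For every $(D,T)$-configuration $\cQ$, the following hold with probability at least $1-\eps$.
\begin{enumerate}
\item[(i)] $a(k')-a(k)\le\alpha(k'-k)+\eps T$ whenever $k\le k'\le T$, and the same is true of $b$.
\item[(ii)] $\min(a(T),b(T))\ge\log\#\cQ-\alpha(T+D)-\eps T$.
\item[(iii)] There exists $t\in[0,T]$ with $a(t),b(t)\le\eps T$, such that
\begin{equation}\label{key}
b(T)+\frac{1-\alpha}{\alpha}\,a(D-t)\le\alpha(T-t)+\eps T,
\end{equation}
or such that \eqref{key} holds with $a$ and $b$ exchanged.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove the proposition with $O(\eps T)$ in place of $\eps T$. We may suppose that $1/\eps$ is an integer.

By (C1) and Lemma \ref{info}(b), we have $a(k')-a(k)\preceq\alpha(k'-k)$, and similarly for $b$. Apply this to the multiples of $\eps T$, and use Markov's inequality and monotonicity. This gives (i) with probability tending to 1 as $T\to\infty$.

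Next, $\log\#\cQ=\iota(x,u)+\iota(y,v\,|\,x,u)$. The first term is $\preceq\alpha(T+D)$. By (C1) and (C2), the triple $(x,u,y_T)$ controls $(y,v)$, so the second term is $\preceq b(T)$. The same holds for $a$. This gives (ii) with probability tending to 1.

Let $\Omega$ be the event that (i) holds and (iii) fails, where the implicit constant in (iii) is large. We suppose that $\PP(\Omega)\ge\eps/2$ and derive a contradiction.

Let $m$ be a large integer, and let $M$ be given by Lemma \ref{sat}. We may suppose that $T$ is a multiple of $m/\eps$, since raising $T$ by a bounded amount affects only the error terms. We write $o(T)$ for any non-negative random variable whose expectation is at most $\eta(m)T$ for all large $T$. Here $\eta(m)\to0$ as $m\to\infty$ with $\eps$ fixed, uniformly in $\cQ$. For example, the errors in $T/m$ inequalities of the form $\xi\preceq\xi'$ add up to $o(T)$. Put
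\[
\Delta a_j=a(j+m)-a(j),\qquad \Delta b_i=b(i+m)-b(i).
\]

\medskip\noindent\textbf{Choosing the first scale.}
If $\max(a(T),b(T))\le\eps T$, then (iii) holds with $t=T$. So on $\Omega$ there is a least $\nu\in\{1,\dots,1/\eps\}$ such that $a$ or $b$ exceeds $\nu\eps^2T$ at the point $\nu\eps T$. By pigeonholing and symmetry, there is an event $\Omega'\subset\Omega$ of probability at least $\eps^2/4$ on which $\nu$ is constant and the function in question is $b$. With $t_0=(\nu-1)\eps T$, on $\Omega'$ we have
\[
a(t_0),b(t_0)\le\eps T,\qquad b(t_0+\eps T)-b(t_0)>\eps^2T.
\]

Choose $i$ uniformly among the multiples of $m$ in $[t_0,t_0+\eps T)$, independently of everything else. By (i), we have $a(i),b(i)=O(\eps T)$ on $\Omega'$. Since each $\Delta b_i\preceq m$, the number of values of $i$ with $\Delta b_i\ge\eps m/2$ is at least $(\eps^2T/2-o(T))/m$ on $\Omega'$. Hence for large $m$ and $T$, the event
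\[
G=\Omega'\cap\{i\ge M,\ \Delta b_i\ge\eps m/2\}
\]
has probability at least $\eps^3/16$.

\medskip\noindent\textbf{Revealing the point one block at a time.}
Fix $i\ge M$. Associate to each quadruple the flag $(x,\gamma)$ with $\gamma=\Phi(\cdot,y,v)$, and use the notation of Section \ref{satSec}. Let $J$ be the largest multiple of $m$ with $J\le D-i$. If $J<i+m$, then (i) shows that (iii) holds on $G$ with $t=i$. So we may assume $J\ge i+m$.

By (C2), $\cP_{i,i}$ determines $y$ to within $O(2^{-i})$. Thus
\begin{equation}\label{start}
\iota(y\,|\,\cP_{i,i})\preceq\alpha(T-i).
\end{equation}
The triple $(x,u,y_i)$ determines $\gamma(x)$ to within $O(2^{-D})$. By (C2) it determines $v$, and hence $\theta$, to within $O(2^{-i})$. So it controls $\cP_{i,j}$ for each $j\le J$. In particular,
\begin{equation}\label{end}
b(T)-b(i)\preceq\iota(y\,|\,x,u,y_i)\preceq\iota(y\,|\,\cP_{i,J}).
\end{equation}

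Let $j$ be a multiple of $m$ with $i<j\le J$. We pass from $\cP_{i,j-m}$ to $\cP_{i,j}$ by revealing first $[x]_j$ and then $W=[\zeta_i]_{i+j}$. By Lemma \ref{info}(c), each of these steps decreases the information function of $y$ by an amount that is $\succeq0$. Write $\cG=(\cP_{i,j-m},[x]_j)$ and $h_j=\iota(W|\cG)$. By Lemma \ref{info}(a), the decrease in the second step equals
\[
\iota(y|\cG)-\iota(y|\cG,W)=h_j-\iota(W|\cG,y).
\]

We claim that $\iota(W|\cG,y)\preceq\alpha m$. Given $\cG$ and $y$, fix a point $x_*$ of the cell $[x]_j$ that lies in the first side of $R$. Since $j\ge i$, we have $|\gamma'-\theta^{(i)}|\lesssim2^{-i}$ on this cell. Therefore
\[
\zeta_i=\Phi(x_*,y,v)-\theta^{(i)}x_*+O(2^{-i-j}).
\]
The map $v\mapsto\Phi(x_*,y,v)$ is bi-Lipschitz, so $\cG$ and $y$ confine $v$ to an interval of length $O(2^{m-i-j})$. By (C1), $W$ then takes $O(2^{\alpha m})$ values. This proves the claim.

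The total decrease in passing from $\cP_{i,j-m}$ to $\cP_{i,j}$ is thus $\succeq(h_j-\alpha m)_+$. Summing over $j$ and using \eqref{start} and \eqref{end}, we obtain
\begin{equation}\label{budget}
b(T)-b(i)+\sum_j(h_j-\alpha m)_+\le\alpha(T-i)+o(T).
\end{equation}

\medskip\noindent\textbf{Counting saturated blocks.}
Let $i+M\le j\le J$. The triple $(x,u,y_i)$ controls $\cP_{i,j-M}$. By (C2), this triple together with $[\theta]_{i+m}$ controls $y_{i+m}$. Similarly, $(y,v,x_j)$ controls $\cC_{i-M,j}$, and $[x]_{j+m}$ controls $x_{j+m}$. Lemma \ref{info} now gives
\[
\Delta b_i\preceq\iota\big([\theta]_{i+m}\,\big|\,\cP_{i,j-M}\big),\qquad \Delta a_j\preceq\iota\big([x]_{j+m}\,\big|\,\cC_{i-M,j}\big).
\]
Take $m$ so large that $\sqrt m\le\eps m/4$. By Markov's inequality,
\[
\PP\big(\Delta b_i\ge\eps m/2,\ \ \Delta a_j\ge\eps m,\ \ h_j\le m-\sqrt m\big)\le O\big(1/(\eps m)\big)+\PP(\mathrm{Bad}(i,j)).
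\]
Multiply by $m$, sum over $j$, and average over the $\eps T/m$ values of $i$. By Lemma \ref{sat}, the result is $o(T)$.

Let $\mathcal N$ be the number of multiples $j$ of $m$ in $[i+M,J]$ with $\Delta a_j\ge\eps m$. We have shown that on $G$,
\begin{equation}\label{cost}
\sum_j(h_j-\alpha m)_+\ge(1-\alpha)m\mathcal N-o(T).
\end{equation}
On the other hand, $\Delta a_j\preceq\alpha m$ for each $j$, and $J+m\ge D-i$. Therefore
\begin{equation}\label{gain}
a(D-i)\le a(i)+\alpha m\mathcal N+\eps T+o(T).
\end{equation}

Since $\PP(G)\ge\eps^3/16$, for large $m$ there is an outcome in $G$ at which each term $o(T)$ in \eqref{budget}--\eqref{gain} is at most $\eps T$. At this outcome, these three inequalities give (iii) with $t=i$. This contradicts $G\subset\Omega$.
\end{proof}

\begin{cor}\label{count}
Let $0<\alpha<1$ and $K,\eps>0$. If $T$ is sufficiently large, then every $(D,T)$-configuration satisfies $\log\#\cQ\le(e(\alpha)+\eps)T$.
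\end{cor}
\begin{proof}
Fix an outcome for which the conclusions of Proposition \ref{main} hold. Write
\[
\lambda=1-D/T,\qquad \tau=t/T,\qquad \mu=T^{-1}\log\#\cQ-\alpha(2-\lambda).
\]
By (i) and (ii), both $a(D-t)$ and $b(D-t)$ are at least $(\mu-\alpha(\lambda+\tau)-2\eps)T$. So (iii) gives
\[
\mu+\frac{1-\alpha}{\alpha}\big(\mu-\alpha(\lambda+\tau)\big)_+\le\alpha(1-\tau)+O(\eps).
\]
If $\alpha\le1/2$, then $(1-\alpha)/\alpha\ge1$, and hence $2\mu\le\alpha(1+\lambda)+O(\eps)$. If $\alpha\ge1/2$, we instead get
\[
\mu/\alpha\le\alpha+(1-\alpha)\lambda+(1-2\alpha)\tau+O(\eps)\le\alpha+(1-\alpha)\lambda+O(\eps).
\]
In both cases $\mu+\alpha(2-\lambda)\le e(\alpha)+O(\eps)$. It remains to rescale $\eps$.
\end{proof}

\section{Energy dispersion}\label{energySec}
In this section we prove the upper bounds in Theorems \ref{energy} and \ref{four}. Throughout this section and the next, we take $\delta=2^{-T}$ and replace each set by a maximal $\delta$-separated subset. It then suffices to count tuples that satisfy the relevant equation up to an error $O(\delta)$.

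\begin{proof}[Proof of Theorem \ref{four}]
Near each zero of $F$, the zero set is a graph $x'=\Phi(x,y,y')$ with $\partial_{y'}\Phi\ne0$. Up to a non-zero factor, \eqref{MA} is the Jacobian of $(y,y')\mapsto(\Phi,\partial_x\Phi)$. The hypotheses are symmetric in $(x,x')$ and $(y,y')$. By the inverse function theorem and compactness, the solutions therefore split into $O(1)$ many $(T,T)$-configurations, with $u=x'$ and $v=y'$. Now apply Corollary \ref{count}. Optimality is shown in Section \ref{exSec}.
\end{proof}

For $F=P(x,y)-P(x',y')$, the determinant \eqref{MA} vanishes on the diagonal. The next lemma says that curvature restores non-degeneracy after a rescaling.

\begin{lem}\label{rescale}
Let $P$ be curved at a point. Then there are a square $S$ centered at that point and constants $K',C'$ with the following property. Let $A,B$ be $\delta$-separated and upper $(\alpha,K)$-regular, let $0\le l\le T-C'$, and fix a sign. Consider any non-empty set of quadruples satisfying
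\[
(x,y),(x',y')\in(A\times B)\cap S,\qquad P(x,y)-P(x',y')=O(\delta),\qquad 2^{-l-1}<\pm(y'-y)\le2^{-l}.
\]
In the variables $u=2^l(x'-x)$ and $v=2^l(y'-y)$, this set is a $(T-l,T)$-configuration with constants $\alpha$ and $K'$.
\end{lem}
\begin{proof}
Condition (C1) holds because upper regularity is invariant under translations and dilations.

For small $w$, the equation $P(x',y+w)=P(x,y)$ has a solution $x'=x+w\Psi(x,y,w)$, where $\Psi$ is smooth and $\Psi(x,y,0)=-\partial_yP/\partial_xP$. Let $r=2^{-l}$, which is at most twice the side-length of $S$, and define
\[
\Phi(x,y,v)=v\,\Psi(x,y,rv),\qquad 1/2\le\pm v\le1.
\]
Since $\partial_xP\neq0$, our quadruples satisfy $u=\Phi(x,y,v)+O(2^{l-T})$.

Write $g=\log|\Psi|$. After a smooth change of coordinates in the target, the two maps in (C2) become
\[
\big(x,\ y,\ \log|v|+g(x,y,rv)\big)\qquad\text{and}\qquad\big(x,\ \log|v|+g(x,y,rv),\ \partial_xg(x,y,rv)\big).
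\]
When $r=0$, both are triangular after reordering the coordinates. The first is clearly bi-Lipschitz. The second is bi-Lipschitz because $\partial_x\partial_yg(x,y,0)\ne0$, which is the curvature hypothesis. For $r>0$, they differ from these maps by $O(r)$ in Lipschitz norm. So (C2) holds if $S$ is small enough.

Finally, if $C'$ is large, then $u$ has a fixed sign and $|u|$ is comparable to 1. The same argument therefore applies with the roles of $x$ and $y$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}(a)]
Cover $[0,1]^2$ by $O(1)$ squares $S$ given by Lemma \ref{rescale}. Let $n_S(k)$ be the number of pairs in $(A\times B)\cap S$ with $\lfloor P/\delta\rfloor=k$. By Cauchy--Schwarz, the number of quadruples to be counted is $O\big(\sum_S\sum_kn_S(k)^2\big)$. So we may assume that $(x,y)$ and $(x',y')$ lie in the same square.

There are $O(\delta^{-2\alpha})$ such quadruples with $|y-y'|\le2^{C'}\delta$. The rest form $O(T)$ configurations, and we apply Corollary \ref{count} to each of them.
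\end{proof}

\section{Three variables and distances from three points}\label{threeSec}
In this section we prove Theorem \ref{three}(a) and Corollary \ref{pins}. For the first, the bound on $\#\cQ$ from Corollary \ref{count} is not enough, and we use Proposition \ref{main} directly.

\begin{proof}[Proof of Theorem \ref{three}(a)]
We may suppose that $T=3L$ for an integer $L$. Let $X$ be the set of triples in $A\times B\times C$ with $P(x,y)-z=O(\delta)$.

Near each of its points, the surface $z=P(x,y)$ is the graph of a curved function over each of the three coordinate planes. After splitting $X$ into $O(1)$ parts, we may assume that $X$ lies in a cube so small that Lemma \ref{rescale} applies to all three of these functions. The three coordinates now play symmetric roles. Write $\#X=2^{sT}$ and $\eta=s-5\alpha/3$. Our goal is to show that
\begin{equation}\label{goal}
\eta\le\frac{2\alpha^2}{3(1+\alpha)}+O(\eps).
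\end{equation}

\medskip\noindent\textbf{Choosing the largest fibers.}
For $k=1,2,3$, a \emph{$k$-class} is the set of triples in $X$ that have a given $k$-th coordinate and lie in a given dyadic cube of side-length $2^{-L}$. By dyadic pigeonholing, there are numbers $N_1,N_2,N_3$ and a set $X'\subset X$ with $\#X'\gtrsim T^{-3}\#X$, such that every $k$-class meeting $X'$ has between $N_k$ and $2N_k$ elements. Permuting the coordinates, we may assume that $N_3$ is the largest. Write $N_3=2^{fT}$.

The set $X$ meets $O(2^{2\alpha L})$ of the cubes, and each cube contains $O(2^{2\alpha L})$ many 3-classes. Hence $N_3\gtrsim2^{-4\alpha L}\#X'$, and so
\begin{equation}\label{flow}
f\ge s-4\alpha/3-\eps=\eta+\alpha/3-\eps.
\end{equation}

At most $\#X/N_3$ of the 3-classes meet $X'$. By Cauchy--Schwarz, there are $\gtrsim T^{-6}N_3\#X$ ordered pairs $(x,y,z),(x',y',z)\in X'$ lying in a common 3-class. Only $O(\#X)$ of these have $|y-y'|\le2^{C'}\delta$. If those make up half of the pairs, then $f\le\eps$, and \eqref{flow} gives \eqref{goal}.

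Otherwise we pigeonhole the size and sign of $y'-y$. By Lemma \ref{rescale}, we obtain an integer $l\ge L$ and a $(T-l,T)$-configuration $\cQ$ with
\[
\log\#\cQ\ge(s+f-\eps)T.
\]
Write $\lambda=l/T$, so that $\lambda\ge1/3$.

\medskip\noindent\textbf{Applying Proposition \ref{main}.}
Given $y$ and $x_L$, the triple $(x,y,z)\in X'$ lies in one of $O(1)$ many 2-classes. So $x$ takes $O(N_2)$ values. Together with the same argument for 1-classes, this gives
\[
a(T)-a(L)\preceq fT,\qquad b(T)-b(L)\preceq fT.
\]
Fix an outcome for which these inequalities hold with error $\eps T$, and for which the conclusions of Proposition \ref{main} hold. By (ii),
\begin{align}
\min(a(T),b(T))&\ge\big(\eta+f+\alpha(\lambda-\tfrac13)-O(\eps)\big)T,\label{total}\\
\min(a(L),b(L))&\ge\big(\eta+\alpha(\lambda-\tfrac13)-O(\eps)\big)T.\label{top}
\end{align}

We may assume that $\eta$ exceeds a large multiple of $\eps$. Let $t=\tau T$ be as in (iii). Since $a(t)\le\eps T$, \eqref{top} implies that $t<L$. Then (i) and \eqref{top} give
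\[
\alpha(\tfrac13-\tau)\ge\eta+\alpha(\lambda-\tfrac13)-O(\eps)\ge\alpha(\lambda-\tfrac13).
\]
Thus $\lambda+\tau\le2/3$, which says that $D-t\ge L$ for $D=T-l$. By monotonicity and \eqref{top}, both $a(D-t)$ and $b(D-t)$ are at least $(\eta-O(\eps))T$. Inserting this and \eqref{total} into \eqref{key}, we find that
\[
\eta+f+\frac{1-\alpha}{\alpha}\,\eta\le\alpha+O(\eps).
\]
By \eqref{flow}, it follows that $\frac{1+\alpha}{\alpha}\eta\le\frac{2\alpha}{3}+O(\eps)$. This is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pins}]
Let $\phi_i(q)=|q-p_i|^2$. By the computation in \cite[Section 5.1]{RZ}, there is an algebraic curve $\Gamma$, containing the points $p_i$, off which the gradients of the $\phi_i$ are pairwise independent and the Blaschke curvature of $(\phi_1,\phi_2,\phi_3)$ is non-zero.

Cover $\RR^2\setminus\Gamma$ by countably many compact sets $U$, on each of which $(\phi_1,\phi_2)$ is a bi-Lipschitz coordinate system and $\phi_3=P(\phi_1,\phi_2)$ with $P$ curved on a square. For each $\alpha'\in(\alpha,1)$, the sets $\phi_i(X\cap U)$ are upper $(\alpha',K)$-regular for some $K$. After an affine rescaling, Theorem \ref{three}(a) shows that $X\cap U$ has upper box dimension at most $\sigma(\alpha')$. Let $\alpha'\to\alpha$.

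The three gradients span $\RR^2$ at every point. So apart from finitely many points, $\Gamma$ is a countable union of arcs, on each of which one of the three distance functions is bi-Lipschitz. Hence $\dim_P(X\cap\Gamma)\le\alpha$. The corollary follows from the countable stability of packing dimension.
\end{proof}

\section{Examples}\label{exSec}
In this section we prove Theorems \ref{three}(b) and \ref{energy}(b), and the optimality claim in Theorem \ref{four}. In each case we put a grid, adapted to $P$, inside each of many small balls. This is a variant of the ``railroad tracks'' of Katz and Tao \cite{KT}.

\subsection{Building blocks}
Let $N$ be a large integer, let $\rho=N^{-1/\alpha}$, and assume that $\rho\le1/(4N)$. Constants in this section may depend on $N$. Define
\[
W_n=\Big\{\frac1N\sum_{k=1}^nd_k\rho^k\colon d_k\in\{0,\dots,N-1\}\Big\}.
\]
This set has $\rho^{-\alpha n}$ elements, is $\rho^n/(2N)$-separated, and is upper $(\alpha,O(1))$-regular.

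Given $\delta<r<1$, choose $n$ so that $\rho^n$ is comparable to $\delta/r$, and put $W=rW_n$. Adding digit by digit, we see that if $N$ is large in terms of $\eps$, then
\begin{equation}\label{digits}
\#(W+W)\le(2N)^n\lesssim(r/\delta)^{\alpha+\eps},\qquad \#\{(w,w')\in W^2\colon w+w'\in W\}\ge(N^2/2)^n\gtrsim(r/\delta)^{2\alpha-\eps}.
\end{equation}

Let $\Lambda$ be a compact smooth arc in $(0,1)^2$ on which $x$ and $y$ are bi-Lipschitz. Transport a suitable set $W_{n'}$ to $\Lambda$, with $\rho^{n'}$ a large constant multiple of $r$. This gives $\gtrsim r^{-\alpha}$ points, which we call \emph{centers}. Their images under any function that is bi-Lipschitz on $\Lambda$ form an upper regular set, separated by a large multiple of $r$. Suppose we replace each of these images by a bi-Lipschitz copy of $W$ within distance $O(r)$ of it. The resulting set is upper $(\alpha,O(1))$-regular, as one sees by treating the scales above and below $r$ separately.

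\subsection{Three variables}
Let $(x_0,y_0)$ be a center and $z_0=P(x_0,y_0)$. Define $f_0$ and $g_0$ near 0 by
\[
P(f_0(s),y_0)=z_0+s,\qquad P(x_0,g_0(t))=z_0+t.
\]
Then $P(f_0(s),g_0(t))=z_0+s+t+\kappa st+O(|s|^3+|t|^3)$ for some $\kappa=O(1)$. Set $h(s)=s+\kappa s^2/2$, $f=f_0\circ h$, and $g=g_0\circ h$. We obtain
\begin{equation}\label{cubic}
P(f(s),g(t))=z_0+h(s+t)+O(|s|^3+|t|^3).
\end{equation}

Take $r=c\delta^{1/3}$ with $c$ small. Choose $\Lambda$ so that $x$, $y$, and $P$ are all bi-Lipschitz on it. Let $A$, $B$, and $C$ be the unions, over all centers, of $f(W)$, $g(W)$, and $z_0+h(W)$ respectively. These sets are upper $(\alpha,O(1))$-regular.

By \eqref{cubic}, each center and each pair $w,w'\in W$ with $w+w'\in W$ gives a triple with $|P(x,y)-z|\le\delta$. These triples are $\gtrsim\delta$-separated. By \eqref{digits},
\[
N_\delta(A,B,C)\gtrsim r^{-\alpha}(r/\delta)^{2\alpha-\eps}\gtrsim\delta^{-5\alpha/3+2\eps/3}.
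\]
This proves Theorem \ref{three}(b).

\begin{rem}\label{twothirds}
Let $0<\beta<2$, and repeat the construction with $\alpha=\beta/2$. This time take as centers any $r$-separated planar set with about $r^{-\beta}$ points, of which $O((R/r)^\beta)$ lie in each ball of radius $R\ge r$. Let $X$ be the $\delta$-neighborhood of the union of the sets $f(W)\times g(W)$.

Then $\cE_\delta(X)$ is comparable to $\delta^{-\beta}$, and $\cE_\delta(X\cap B)\lesssim(R/\delta)^\beta$ for each ball $B$ of radius $R\geq\delta$. By \eqref{digits} and \eqref{cubic}, the images of $X$ under $x$, $y$, and $P$ all have $\delta$-covering number
\[
\lesssim r^{-\beta}(r/\delta)^{\beta/2+\eps}\lesssim\delta^{-2\beta/3-\eps}.
\]
So for every 3-web, and in particular for the distances from any three points, the exponent $\beta/2+c$ in \cite{RZ} cannot exceed $2\beta/3$.
\end{rem}

\subsection{Four variables}
Take $r=c\delta^{1/2}$ with $c$ small, and let $\Lambda$ be an arc of a level curve $P=z_0$. Let $A$ and $B$ be the unions, over all centers, of
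\[
x_0+W/\partial_xP(x_0,y_0)\qquad\text{and}\qquad y_0+W/\partial_yP(x_0,y_0).
\]
At the point corresponding to $w_1,w_2\in W$ we have $P=z_0+w_1+w_2+O(r^2)$, whichever center we use. So each pair of centers, together with each solution of $w_1+w_2=w_3+w_4$ in $W$, contributes to $E_\delta(A,B)$. By \eqref{digits} and Cauchy--Schwarz,
\[
E_\delta(A,B)\gtrsim r^{-2\alpha}(r/\delta)^{3\alpha-\eps}\gtrsim\delta^{-5\alpha/2+\eps/2}.
\]
This proves Theorem \ref{energy}(b).

Finally, choose two distinct nearby points of $\Lambda$, and restrict $(x,y)$ and $(x',y')$ to very small squares around them. By the proof of Lemma \ref{rescale}, the function $F=P(x,y)-P(x',y')$ satisfies the hypotheses of Theorem \ref{four} on the product of these squares. The same construction, with centers in each of the two squares, gives $\gtrsim\delta^{-5\alpha/2+\eps/2}$ solutions. After an affine rescaling, this shows that the exponent in Theorem \ref{four} is optimal for $\alpha\le1/2$.

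\begin{thebibliography}{99}

\bibitem{Bl} W. Blaschke. \emph{Einf\"uhrung in die Geometrie der Waben}. Birkh\"auser, 1955.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682, 2026.

\bibitem{DO} C. Demeter and W. O'Regan. New discretised polynomial expander and incidence estimates. arXiv:2601.01264, 2026.

\bibitem{ES} G. Elekes and E. Szab\'o. How to find groups? (And how to use them in Erd\H{o}s geometry?). \emph{Combinatorica} 32: 537--571, 2012.

\bibitem{Ho} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180: 773--822, 2014.

\bibitem{KT} N. Katz and T. Tao. Some connections between Falconer's distance set conjecture and sets of Furstenburg type. \emph{New York J. Math.} 7: 149--187, 2001.

\bibitem{LPPS} J. Li, M.-Q. Pham, T. Pham, and C.-Y. Shen. Explicit dimension expansion for analytic maps and spectral averaging for Jacobi operators with singular site laws. arXiv:2611.41745, 2026.

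\bibitem{MRWZ} M. Makhul, O. Roche-Newton, A. Warren, and F. de Zeeuw. Constructions for the Elekes--Szab\'o and Elekes--R\'onyai problems. \emph{Electron. J. Combin.} 27(1), 2020.

\bibitem{Or} T. Orponen. On the projections of Ahlfors regular sets in the plane. arXiv:2410.06872, 2024.

\bibitem{OR} T. Orponen and K. Ren. On the projections of almost Ahlfors regular sets. arXiv:2411.04528, 2024.

\bibitem{OS} T. Orponen and P. Shmerkin. Spread-out Furstenberg sets I: the sticky case. arXiv:2610.13677, 2026.

\bibitem{Ph} M.-Q. Pham. On Hausdorff dimensions of $k$-point configuration sets and Elekes--R\'onyai type theorems. arXiv:2603.03567, 2026.

\bibitem{RSZ} O. E. Raz, M. Sharir, and F. de Zeeuw. Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited. \emph{Duke Math. J.} 165: 3517--3566, 2016.

\bibitem{RSZ4} O. E. Raz, M. Sharir, and F. de Zeeuw. The Elekes--Szab\'o theorem in four dimensions. \emph{Israel J. Math.} 227, 2018.

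\bibitem{RZ} O. E. Raz and J. Zahl. On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes--R\'onyai theorem. \emph{Geom. Funct. Anal.} 34, 2024. arXiv:2108.07311.

\bibitem{SZ} J. Solymosi and J. Zahl. Improved Elekes--Szab\'o type estimates using proximity. \emph{J. Combin. Theory Ser. A} 201, 2024.

\bibitem{Wu} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. arXiv:2503.21923, 2025.

\end{thebibliography}
\end{document}
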